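\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rek}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\vol}{vol}

\title{Tight Bounds for the Polyhedral Decision Problem\\ via a Tyler-Type M-Estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding whether a point lies in a fixed polytope by few linear tests is a basic problem in computational geometry. In 1980 Yao and Rivest bounded the number of tests from below by counting faces. The known general upper bounds, however, ignore the face structure and can be larger by a factor of the dimension. We show that for a polytope in $\R^d$ with $N$ flags, given by $L$-bit inequalities, the optimal depth of a deterministic linear decision tree lies between $\frac12\log(N/d!)$ and $O(\log N+d\log L)$. For every polytope of polynomial bit size this determines the depth up to a constant factor and an additive $O(d\log d)$. We also show that the additive term is necessary. In particular, membership in any $0/1$ polytope takes $O(d\log d)$ tests, which is optimal in the worst case. Our tree cuts through a Tyler-type M-estimator of regularized slack vectors, and then thresholds the slacks to discard facets.
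\end{abstract}

\section{Introduction}

Many verification tasks ask whether a vector $x\in\R^d$ belongs to a polyhedron that is known in advance. Examples include checking that a table of distances is a metric, or that a given solution of a combinatorial problem is optimal. The \emph{polyhedral decision problem} of Yao and Rivest \cite{YR} asks for $D(P)$, the least number of adaptively chosen linear tests that decide whether $x\in P$.

Yao and Rivest proved that $D(P)\ge\frac12\log f_s$, where $f_s$ is the number of $s$-dimensional faces of $P$. Graham, Yao and Yao \cite{GYY} showed that for polyhedra related to shortest paths this count gives only a bound linear in the dimension. For sorting problems, Fredman \cite{Fr} proved that counting gives the right answer up to an additive linear term. For general polytopes it has, to our knowledge, remained open how far the count of faces can be from $D(P)$.

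The known general upper bounds solve a harder problem: they locate $x$ in the arrangement of all $M$ facet hyperplanes. Following Meyer auf der Heide \cite{MadH} and Meiser \cite{Me}, Ezra and Sharir \cite{ES} obtained depth $\tilde O(d^2\log M)$. For integer coefficients of size at most $W$, Kane, Lovett and Moran \cite{KLM} obtained $O(d\log(dW)\log M)$. Hopkins, Kane, Lovett and Mahajan \cite{HKLM} gave a randomized tree of expected depth $O(d\log^2d\log M)+d^{1+o(1)}$. A generic arrangement has at least $(M/d)^d$ cells, so this route cannot in general go below $d\log(M/d)$. The polytope is only one of these cells, and it may have far fewer faces.

In this paper we center our cuts with an idea from robust statistics. Goes, Lerman and Nadler \cite{GLN} estimate a sparse shape matrix from heavy tailed data in three moves. They regularize, they cancel the arbitrary length of each sample by the self-consistent weights of Tyler's M-estimator \cite{Ty}, and they threshold. We apply similar weights to the candidate positions of $x$. In the local geometry of a polytope, distances between candidates are extremely heavy tailed, and Tyler-type weights yield a cut that splits the candidates evenly.

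Our contributions are as follows. First, Section~\ref{sec:main} defines the estimator and states its separation property. Second, Theorem~\ref{thm:main} bounds $D(P)$ from above and below in terms of the number of flags of $P$. For bit size polynomial in $d$, the bounds match up to a constant factor and an additive $O(d\log d)$. Third, Theorem~\ref{thm:gap} gives polytopes with only $2^{O(d\log\log d)}$ faces that need $\Omega(d\log d)$ tests. So the Yao--Rivest bound is not tight in general, and the additive term cannot be removed. For $0/1$ polytopes, Corollary~\ref{cor:lattice} gives the optimal worst-case depth $\Theta(d\log d)$. Since $\log M$ can then be of order $d\log d$, all the upper bounds quoted above are at least quadratic in $d$ on this class.

The theorems are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}, and the lemmas in the appendix. From \cite{GLN} we take the use of Tyler-type weights, with a location estimator in place of a scatter estimator. We do not need their concentration results.

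Several other ideas have precedents. Tyler's scatter estimator, known in this area as the Forster transform, was applied to the hyperplanes of an arrangement in \cite{KLM2,HKLM}. Recentering a point set and cutting it in a random direction underlies the separators of \cite{MTTV}. Our local norms are those of Macbeath regions, which were used for approximate membership in fixed dimension in \cite{AFM,AM}. Their relation to flags appears in \cite{VW}. Measuring progress by the number of surviving far pairs is due to Dasgupta \cite{Da}, and bases of maximal volume are used as in \cite{AK}. The proof of Theorem~\ref{thm:gap} combines a volume count in the spirit of \cite{BLY} with Gluskin's net argument \cite{Gl}. For recent work on linear decision trees in integer programming, see \cite{Gu}.

\section{Problem Setting}\label{sec:setting}

\paragraph{Notation.} We write $\log$ and $\ln$ for the binary and natural logarithms. The Euclidean norm is $|\cdot|$, its unit ball is $\B$, and $\lin$ denotes linear span. All constants in $O(\cdot)$ are absolute. Throughout, $P\subset\R^d$ is a polytope with nonempty interior and $d\ge2$.

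\paragraph{Linear Decision Trees.} Each inner node of such a tree holds an affine function of $x$ and branches on its sign, which is $-$, $0$ or $+$. Each leaf accepts or rejects. We let $D(P)$ be the least depth of a tree that accepts exactly the points of $P$. The input is an arbitrary real vector, and only the tests are counted.

\paragraph{Flags and the Slack Ratio.} A \emph{flag} of $P$ is a chain of faces, one of each dimension $0,\dots,d$. Let $N=N(P)$ be the number of flags. Then $N/d!$ is the number of vertices if $P$ is simple, and the number of facets if $P$ is simplicial.

The slack matrix of $P$ lists the slack of each vertex in each facet inequality. We say that $P$ has \emph{slack ratio at most} $\Delta\ge4$ if its rows and columns can be multiplied by positive numbers so that all nonzero entries lie in $[1,\Delta]$. Every polytope has a finite slack ratio. If $P$ is given by integer inequalities with $L$-bit coefficients, $L\ge2$, then Cramer's rule allows $\log\Delta=O(d(L+\log d))$.

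\paragraph{Problem Statement.} We consider two questions: (i) does the face structure of $P$ give an upper bound on $D(P)$ that matches the counting lower bound? (ii) By how much can the lower bound fail?

\section{Polytope Membership by M-Estimation}\label{sec:main}

\subsection{A Regularized Tyler-Type Center}

A point of $P$ will be represented by a vector of positive slacks. Let $A$ be an affine subspace of $\R^M$ of dimension at most $n$, and let $A_+$ consist of its points with all coordinates positive. For $y,y',p\in A_+$ and $v\in A-A$, put
\[
\rho(y,y')=\max_i|\ln(y_i/y_i')|,\qquad \|v\|_p=\max_i|v_i|/p_i .
\]
Let $|\cdot|_p$ be the Euclidean norm on $A-A$ whose unit ball is the ellipsoid of largest volume inside $\{\|v\|_p\le1\}$. This ellipsoid is unique, hence continuous in $p$, and John's theorem gives
\begin{equation}\label{eq:john}
\|v\|_p\le|v|_p\le\sqrt n\,\|v\|_p .
\end{equation}

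Let $y$ have a finitely supported law $\nu$ on $A_+$. Its mean can be a poor place to cut: if a coordinate is uniform on $\{2,4,\dots,2^j\}$, only a fraction $O(\log j/j)$ lies above the mean. We therefore divide each sample by its own distance from the center. For $0<r\le1$, define a center $p\in A_+$ by
\begin{equation}\label{eq:tyler}
\E\big[w(y)(y-p)\big]=0,\qquad w(y)=\frac1{r+|y-p|_p}.
\end{equation}
This is a regularized form of the location equation that accompanies Tyler's estimator \cite{Ty,HR}, with the scatter matrix tied to the location. The next lemma, proved in Appendix~\ref{app:sep}, shows that some cut through $p$ is balanced and has a margin.

\begin{lem}\label{lem:sep}
Let $0<r\le1$ and $\delta=2^{-13}r/n$. Suppose that every closed $\rho$-ball of radius $r$ in $A_+$ has $\nu$-measure at most $1/2$. Then Eq.~\eqref{eq:tyler} has a solution $p$, and there is an affine function $f$ on $A$ with $f(p)=0$ such that, for each of the two signs,
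\[
\nu\big\{y:\ \pm f(y')>0\text{ for all }y'\in A_+\text{ with }\rho(y,y')\le\delta\big\}\ge2^{-13}.
\]
\end{lem}

Neither the balance nor the margin depends on the number $M$ of coordinates.

\subsection{Depth of the Resulting Tree}

\begin{thm}\label{thm:main}
Let $P\subset\R^d$ be a polytope with $N$ flags and slack ratio at most $\Delta$. Then
\[
\tfrac12\log(N/d!)\le D(P)\le O(\log N+d\log\log\Delta).
\]
In particular, $D(P)=O(\log N+d\log L)$ if $P$ is given by $L$-bit integer inequalities.
\end{thm}

\begin{thm}\label{thm:gap}
For every sufficiently large $d$ there is a polytope $P\subset\R^d$, given by integer inequalities with coefficients at most $d^3$ in absolute value, with the following properties. Both its number of faces and $N(P)/d!$ are at most $2^{O(d\log\log d)}$, and yet $D(P)\ge\frac14d\log d$.
\end{thm}

\begin{cor}\label{cor:lattice}
If the vertices of $P$ lie in $\{0,\dots,W\}^d$, then $D(P)=O(d\log(dW))$. The maximum of $D(P)$ over $0/1$ polytopes in $\R^d$ is $\Theta(d\log d)$.
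\end{cor}

\begin{rek}
Let $L$ be polynomial in $d$. Then Theorem~\ref{thm:main} gives $D(P)=\Theta(\log N)$ for every polytope with $N\ge(d!)^2$. For every simple or simplicial polytope, it shows that the Yao--Rivest bound is tight up to a constant factor and an additive $O(d\log d)$.
\end{rek}

\begin{rek}
For polytopes with fewer flags, both ends of the interval in Theorem~\ref{thm:main} are attained up to constants. The cube has $N/d!=2^d$ and $D(P)\le2d$, whereas the polytopes of Theorem~\ref{thm:gap} attain the upper bound.
\end{rek}

\section{Preliminaries}\label{sec:prelim}

Put $n=d+1$, and let $C\subset\R^n$ be the cone generated by $P\times\{1\}$. Then $x\in P$ if and only if $h=(x,1)\in C$, and a linear test on $h$ is an affine test on $x$. Write $C=\{h:\ip{a_i}h\ge0\text{ for all }i\}$, with one normal $a_i$ per facet. Scale the normals and the generators of the extreme rays so that their nonzero inner products lie in $[1,\Delta]$.

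For a face $F$ of $C$, possibly $\{0\}$ or $C$, let $I(F)$ be the set of $i$ such that $a_i$ vanishes on $F$. The common kernel of these normals is $\lin F$. Let $g_F$ be a sum of $\dim F$ linearly independent generators in $F$. Let $b_F$ be a sum of $n-\dim F$ linearly independent normals indexed by $I(F)$. With $\Gamma=n^2\Delta$, all faces $F,H$ satisfy
\begin{equation}\label{eq:range}
\begin{aligned}
\ip{a_i}{g_H}&=0\text{ if }i\in I(H),&\qquad \ip{a_i}{g_H}&\in[1,\Gamma]\text{ otherwise},\\
\ip{b_F}{g_H}&=0\text{ if }H\subseteq F,&\qquad \ip{b_F}{g_H}&\in[1,\Gamma]\text{ otherwise}.
\end{aligned}
\end{equation}
The cone has $N$ flags $F_1\subset\dots\subset F_n=C$, where $\dim F_j=j$. Every $h\in C$ can be written for some flag as
\begin{equation}\label{eq:bary}
h=\sum_{j=1}^nc_jg_{F_j},\qquad c_j\ge0 .
\end{equation}
To see this, let $F$ be the smallest face containing $h$. Subtract the largest multiple of $g_F$ that keeps the point in $C$, and repeat in the smaller face so reached.

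We use two elementary lemmas, proved in Appendix~\ref{app:prelim}. The first allows us to reason only about inputs that lie in $C$.

\begin{lem}\label{lem:convex}
Let $K$ be a convex set that meets $C$, and let $F$ be a face. Suppose that $\ip{a_i}h>0$ on $K\cap C$ for $i\notin I(F)$, and that $\ip{a_i}h=0$ on $K$ for $i\in I(F)$. Then $K\subseteq C$.
\end{lem}

\begin{lem}\label{lem:flags}
(a) If $P$ has at most $M$ facets, then $(d+1)!\le N(P)\le d!\binom Md$.

(b) If $P$ is a finite union of $d$-dimensional polytopes $Q_j$, then $N(P)\le\sum_jN(Q_j)$.

(c) $P$ is a union of at most $2^{D(P)}$ polytopes of dimension $d$, each with at most $D(P)$ facets.
\end{lem}

We also use three known facts. First, $m$ linear forms on $\R^n$ have at most $(2em)^n$ sign patterns \cite[Lemma 2.1 of the arXiv version]{KLM}. Second, every convex body in $\R^d$ is an affine image of a body lying between $\B$ and $d\B$ (John). Third, a centrally symmetric convex body $S=-S$ and its polar satisfy $\vol(S)\vol(S^\circ)\le\vol(\B)^2\le(2\pi e/d)^d$ (Blaschke--Santal\'o). For the last two, see \cite{Sc}.

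\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof1}

The upper bound takes three steps: (i) we regularize the slacks and cover $C$ by few sets on which they are nearly constant; (ii) we show that a nearly known slack vector can be thresholded by a short test; and (iii) we combine this test with Lemma~\ref{lem:sep}. The parameters are
\[
r=\frac1{64n^2},\qquad \delta=\frac{2^{-13}r}n,\qquad \Lambda=80n\Gamma^2,\qquad \tau=\frac{\Lambda^{-n-1}}n .
\]

\subsection{Step 1: Regularized Slacks and Types}

For a face $F\ne C$ and a point $h$ with $\ip{b_F}h>0$, define
\[
y^F(h)=\left(\frac{\ip{a_i}h}{\ip{b_F}h}+\tau\right)_{i\in I(F)} .
\]
These vectors lie in an affine space $A$ of dimension less than $n$, and in $A_+$ when $h\in C$. If $f$ is affine on $A$, then $\ip{b_F}hf(y^F(h))$ is linear in $h$. So the sign of $f(y^F(h))$ costs one test.

Let $\epsilon=\delta/4$ and $J=\lceil\epsilon^{-1}\ln(2n\Gamma/(\epsilon\tau))\rceil$. Fix a flag, and prescribe the signs of all the linear forms
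\[
c_j\quad\text{and}\quad c_j-e^{-s\epsilon}c_l,\qquad 1\le j,l\le n,\quad s=0,1,\dots,J .
\]
The points \eqref{eq:bary} whose coefficients have these signs form a \emph{type}. The types cover $C$, and they may overlap. Their number $Z$ is at most $N\cdot O(n^2J)^n$. Since $J=O(n^4\log(n\Delta))$ and $N\ge n!$,
\begin{equation}\label{eq:types}
\log Z=O(\log N+d\log\log\Delta).
\end{equation}
The following lemma is proved in Appendix~\ref{app:types}.

\begin{lem}\label{lem:types}
Let $h,h'$ belong to one type, and let $F\ne C$ be any face with $\ip{b_F}h>0$. Then $\ip{b_F}{h'}>0$ and $\rho(y^F(h),y^F(h'))\le\delta$.
\end{lem}

\subsection{Step 2: Thresholding the Slacks}

Once most candidates are close to a point $q$, we threshold the slacks of $q$ and certify that the facets with large slack are not violated. It is essential that the number of tests be proportional to the gain in dimension. The proof appears in Appendix~\ref{app:thr}.

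\begin{lem}\label{lem:thr}
Let $F\ne C$ be a face, and let $q\in C$ satisfy $\ip{b_F}q>0$. There are a face $G\supsetneq F$ and a system of $2k+1$ homogeneous linear inequalities, where $k=\dim G-\dim F$, such that for every $h\in C$ with $\ip{b_F}h>0$:
\begin{enumerate}
\item[(i)] if $\rho(y^F(h),y^F(q))\le1/(16n)$, then $h$ satisfies the system;
\item[(ii)] if $h$ satisfies the system, then $\ip{a_i}h>0$ for all $i\in I(F)\setminus I(G)$.
\end{enumerate}
\end{lem}

\subsection{Step 3: The Decision Tree}

Let $K\subseteq\R^n$ be the convex set of points consistent with the answers so far. A type is \emph{alive} if it meets $K$. Whenever no type is alive, $K\cap C$ is empty and we reject. We maintain a face $F$, initially $\{0\}$, such that
\begin{equation}\label{eq:inv}
\ip{a_i}h>0\qquad\text{for all }h\in K\cap C\text{ and }i\notin I(F).
\end{equation}
If $F=C$ we accept, which is correct by Lemma~\ref{lem:convex}. For each new face $F\ne C$, we first test the sign of $\ip{b_F}h$.
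\begin{itemize}
\item If it is negative, then $K\cap C$ is empty.
\item If it is zero, we test the at most $n$ normals that sum to $b_F$. If $K$ still meets $C$, all these answers were zero. Then $K\subseteq\lin F$, and we accept by Lemma~\ref{lem:convex}.
\item If it is positive, we repeat the following \emph{attempt} until $F$ changes.
\end{itemize}

\paragraph{An attempt.} Let $m_0$ be the number of alive types. For each of them choose $h_T\in T\cap K$ and put $y_T=y^F(h_T)$. These choices stay fixed during the attempt. Call an ordered pair $(T,T')$ \emph{far} if $\rho(y_T,y_{T'})>2r$, and alive if both its members are.

As long as some far pair is alive, one test removes a fraction $2^{-13}$ of the alive far pairs. Indeed, let $\nu$ be the law of $y_T$ for a uniformly random alive far pair $(T,T')$. A ball of radius $r$ contains at most one member of each far pair, so by symmetry it has $\nu$-measure at most $1/2$. Test the function $f$ of Lemma~\ref{lem:sep}. By Lemma~\ref{lem:types}, $f\circ y^F$ is positive on the whole first member for at least a fraction $2^{-13}$ of the pairs. It is negative on the whole first member for another such fraction. Each of the three answers removes at least one of the two groups.

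The attempt proceeds in rounds $t=1,2,\dots$ as follows.
\begin{enumerate}
\item Make such tests until at most $16^{-t}m_0^2$ far pairs are alive. This takes $O(1)$ tests per round. Let $m_t$ be the number of types now alive.
\item If $m_t\le2^{-t}m_0$, end the attempt.
\item Otherwise choose an alive type $T_t$ that is far from at most $8^{-t}m_0$ alive types. It exists because $16^{-t}m_0^2/m_t\le8^{-t}m_0$. If $t=1$, apply Lemma~\ref{lem:thr} to $q=h_{T_1}$, and fix its face $G$, its system and $k$.
\item If $t=k$, test all $2k+1$ inequalities and end the attempt. If they all hold, replace $F$ by $G$ and call the attempt \emph{successful}.
\end{enumerate}
By Lemma~\ref{lem:thr}(ii), a successful attempt preserves Eq.~\eqref{eq:inv}. Hence every answer of the tree is correct.

\paragraph{The depth.} We claim that an unsuccessful attempt with $t$ rounds leaves at most $2^{-t}m_0$ types alive. This is clear if it ends in item 2. Suppose it ends in item 4, so that $t=k$. For $1\le s<k$,
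\[
m_{s+1}>2^{-s-1}m_0\ge(8^{-s}+8^{-s-1})m_0 .
\]
So some type is far from neither $T_s$ nor $T_{s+1}$, which gives $\rho(y_{T_s},y_{T_{s+1}})\le4r$. Now let $T$ be any type that was alive in round $k$ and is not far from $T_k$. Every $h\in T$ satisfies
\[
\rho(y^F(h),y^F(q))\le\delta+2r+4(k-1)r\le4nr=\frac1{16n}.
\]
By Lemma~\ref{lem:thr}(i), all points of $T$ satisfy the system. As the input violates it, $T$ is no longer alive. Thus at most $8^{-k}m_0$ types survive, and the claim follows.

An attempt with $t$ rounds makes $O(t)$ tests, and $t\le k\le n$. By the claim, the unsuccessful attempts have at most $\log Z+n$ rounds in total, where the term $n$ covers a last attempt that leaves no type alive. A successful attempt with $k$ rounds raises $\dim F$ by $k$, so these have at most $n$ rounds in total. The tests outside the attempts number $O(n)$. The depth is therefore $O(\log Z+n)$, and Eq.~\eqref{eq:types} gives the upper bound. For $L$-bit inequalities, $d\log\log\Delta=O(d\log d+d\log L)$, and $d\log d=O(\log N)$.

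\subsection{The Lower Bound and Corollary~\ref{cor:lattice}}

Write $D=D(P)$. The three parts of Lemma~\ref{lem:flags} give
\[
N\le2^Dd!\binom Dd\le4^Dd!.
\]
This is the argument of \cite{YR}, applied to flags, and it completes the proof of Theorem~\ref{thm:main}. \qed

\medskip
Now let the vertices of $P$ lie in $\{0,\dots,W\}^d$, and triangulate $P$ using its vertices. Each simplex has volume at least $1/d!$ and has $(d+1)!$ flags. By Lemma~\ref{lem:flags}(b), $N\le(d+1)!\,d!\,W^d$.

For each facet choose $d$ affinely independent vertices in it. The slack of a vertex $v$ is proportional to $d!$ times the volume of the simplex that they span with $v$. This number is an integer between $0$ and $d!\,W^d$. So we may take $\Delta=4\,d!\,W^d$, and Theorem~\ref{thm:main} gives $D(P)=O(d\log(dW))$.

Conversely, B\'ar\'any and P\'or \cite{BP} proved that there are $0/1$ polytopes in $\R^d$ with at least $(cd/\log d)^{d/4}$ facets, for an absolute $c>0$. Each facet lies in at least $d!$ flags. For these polytopes, Theorem~\ref{thm:main} gives $D(P)=\Omega(d\log d)$. \qed

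\section{Proof of Theorem~\ref{thm:gap}}\label{sec:proof2}

We construct a polytope in which every polytope with few facets has a tiny share of the volume. Let $d$ be large, $m=\lfloor\frac14d\log d\rfloor$ and $M_0=\lceil d\log^2d\rceil$. The following net is constructed in Appendix~\ref{app:net}.

\begin{lem}\label{lem:net}
There is a family $\mathcal Q$ of at most $d^{14md}$ convex bodies with the following property. For every $d$-dimensional polytope $Q\subseteq[-1,1]^d$ with at most $m$ facets, there are $Q'\in\mathcal Q$ and $x_0\in\R^d$ such that $Q\subseteq x_0+Q'\subseteq Q+d^{-1}\B$.
\end{lem}

Let $\xi_1,\dots,\xi_{M_0}$ be independent standard Gaussian vectors in $\R^d$. Round each coordinate to the nearest multiple of $d^{-2}$ to obtain $\tilde\xi_i$, and put
\[
P=\{x\in[-1,1]^d:\ |\ip{\tilde\xi_i}x|\le1\text{ for all }i\}.
\]
With probability tending to one, all $\xi_i$ and $\tilde\xi_i$ have norm at most $2\sqrt d$, and we assume this. Multiplying the inequalities by $d^2$ then gives integer coefficients of size at most $d^3$.

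There are at most $M=2M_0+2d$ facets, and each nonempty face is cut out by at most $d$ of them. Hence the number of nonempty faces is at most $(eM/d)^d=2^{O(d\log\log d)}$. By Lemma~\ref{lem:flags}(a), the same bound holds for $N(P)/d!$.

\paragraph{The volume of $P$.} Let $x\sim N(0,\sigma^2I)$ with $\sigma=1/(8\sqrt{d\ln d})$. Each inequality of $P$ fails with probability at most $d^{-8}$, so $\Pr(x\in P)\ge1/2$. The density of $x$ is at most $(2\pi\sigma^2)^{-d/2}$. Therefore
\begin{equation}\label{eq:vol}
\vol(P)\ge\tfrac12(2\pi\sigma^2)^{d/2}\ge d^{-0.55d}.
\end{equation}

\paragraph{Polytopes inside $P$.} Suppose that $Q\subseteq P$ has at most $m$ facets and $\vol(Q)\ge d^{-0.8d}$. Take $Q'$ from Lemma~\ref{lem:net}. For $v\in Q-Q$ we have $\ip{\tilde\xi_i}v\le2$ and $|v|\le2\sqrt d$, so $\ip{\xi_i}v\le2+1/d$. For $v\in Q'-Q'$ it follows that $\ip{\xi_i}v\le2+1/d+4/\sqrt d\le3$. Thus
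\begin{equation}\label{eq:event}
\vol(Q')\ge d^{-0.8d}\qquad\text{and}\qquad \xi_1,\dots,\xi_{M_0}\in3(Q'-Q')^\circ .
\end{equation}
For a fixed $Q'$ of this volume, the Blaschke--Santal\'o inequality gives
\[
\vol\big(3(Q'-Q')^\circ\big)\le(6\pi e/d)^dd^{0.8d}\le d^{-0.1d}.
\]
The standard Gaussian density is at most one. So Eq.~\eqref{eq:event} holds for some $Q'\in\mathcal Q$ with probability at most $d^{14md-0.1M_0d}$, which tends to zero.

We may therefore fix $P$ so that every polytope inside it with at most $m$ facets has volume less than $d^{-0.8d}$. If $D(P)\le m$, then Lemma~\ref{lem:flags}(c) gives $\vol(P)<2^md^{-0.8d}\le d^{-0.55d}$. This contradicts Eq.~\eqref{eq:vol}. Hence $D(P)\ge m+1\ge\frac14d\log d$. \qed

\section{Summary and Discussion}

We showed that the number of flags determines the linear decision tree complexity of every polytope of polynomial bit size, up to a constant factor and an additive $O(d\log d)$. We also showed that the additive term is needed.

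Several questions remain. For arbitrary real data, Theorem~\ref{thm:main} holds with the term $d\log\log\Delta$, and we do not know whether this term can be dropped. It enters only through the number of types. Next, our result concerns the number of tests, and we make no claim about the time needed to choose them. Finally, one may ask whether the same bound holds for finding the vertex of $P$ that maximizes an unknown linear function. Our proof does not cover this, since it uses the slacks of the input point itself.

\appendix
\section{Supplementary Details}

\subsection{Proof of Lemma~\ref{lem:sep}}\label{app:sep}

The map $p\mapsto\E[w(y)y]/\E[w(y)]$ is continuous, and it sends the convex hull of the support of $\nu$ into itself. By Brouwer's theorem it has a fixed point $p$, which solves Eq.~\eqref{eq:tyler}.

Put $z=w(y)(y-p)$, so that $\E z=0$ and $|z|_p\le1$. With probability at least $1/2$ we have $\rho(y,p)>r$. In that case $|y-p|_p\ge1-e^{-r}\ge r/2$, and so $|z|_p\ge1/3$. Hence $\E|z|_p\ge1/6$.

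Let $\ip\cdot\cdot_p$ be the inner product of $|\cdot|_p$. For $g\in A-A$ put $X=\ip gz_p$, $\mu=\E|X|$ and $\sigma^2=\E X^2$. If $g$ is standard Gaussian for this inner product, the average of $\mu$ over $g$ is $\sqrt{2/\pi}\,\E|z|_p\ge1/8$. The averages of $\sigma^2$ and of $|g|_p^2/n$ are at most one. So we can fix $g$ with
\[
\mu\ge\frac1{16}+\frac{\sigma^2+|g|_p^2/n}{32}.
\]
Then $\mu^2\le\sigma^2\le32\mu$, whence $\mu\le32$ and $|g|_p\le32\sqrt n$.

Since $\E X=0$, the positive part of $X$ has mean $\mu/2$. Thus $\E[X\mathbf 1(X\ge\mu/4)]\ge\mu/4$, and the Cauchy--Schwarz inequality gives
\[
\Pr(X\ge1/64)\ge\Pr(X\ge\mu/4)\ge\frac{\mu^2}{16\sigma^2}\ge\frac\mu{512}\ge2^{-13}.
\]

Let $f(y)=\ip g{y-p}_p$. If $X\ge1/64$, then $f(y)\ge(r+|y-p|_p)/64$. If also $\rho(y,y')\le\delta$, then $|y_i'-y_i|\le2\delta y_i\le2\delta p_i(1+\|y-p\|_p)$ for all $i$. By Eq.~\eqref{eq:john},
\[
|f(y')-f(y)|\le32\sqrt n\cdot2\delta\sqrt n\,(1+|y-p|_p)\le\frac{r+|y-p|_p}{128}.
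\]
Hence $f(y')>0$. The same argument applies to $-X$ and $-f$. \qed

\subsection{Proofs of Lemmas~\ref{lem:convex} and~\ref{lem:flags}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Suppose that $h_0\in K\cap C$ and $h_1\in K\setminus C$. Let $h$ be the last point of $C$ on the segment from $h_0$ to $h_1$. Then $h\in K\cap C$, and some $i$ has $\ip{a_i}h=0$ and $\ip{a_i}{h_1}<0$. The first relation forces $i\in I(F)$, and the second forces $i\notin I(F)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flags}]
(a) A $k$-dimensional polytope has at least $k+1$ facets, which gives the lower bound. In a flag $F_0\subset\dots\subset F_d=P$, each $F_{k-1}$ is the intersection of $F_k$ with a facet of $P$ that does not contain $F_k$. These $d$ facets are distinct, and their sequence determines the flag.

(b) Given a flag of $P$, choose $v_k$ in the relative interior of $F_k$, and put
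\[
x_k(t)=\frac{v_0+tv_1+\dots+t^kv_k}{1+t+\dots+t^k}\in F_k,\qquad t>0 .
\]
Some $Q_j$ contains $x_d(t)$ along a sequence $t\to0$. For each affine inequality $f\ge0$ defining $Q_j$, the first nonzero number among $f(v_0),\dots,f(v_d)$ is then positive. Hence $Q_j$ contains $x_k(t)$ for all $k$ and all small $t>0$. For fixed $k$ these points affinely span the affine hull of $F_k$. So the sets $Q_j\cap F_k$ form a flag of $Q_j$, and this flag determines the flag of $P$.

(c) Take an optimal tree with no constant tests. A leaf whose set of inputs has nonempty interior is reached by nonzero answers only, so there are at most $2^{D(P)}$ such leaves. The inputs of all other leaves lie in finitely many hyperplanes. Hence $P$ is the union of the closures of the full-dimensional accepting leaves. Each closure is defined by at most $D(P)$ inequalities.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:types}}\label{app:types}

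Let $c,c'$ be the coefficients of $h,h'$ for the flag of the type, and let $S=\{j:F_j\not\subseteq F\}$. By Eq.~\eqref{eq:range}, each of the functionals $b_F$ and $a_i+\tau b_F$, $i\in I(F)$, takes at $h$ the value $\sum_{j\in S}\beta_jc_j$. Here the numbers $\beta_j\in[\tau,2\Gamma]$ do not depend on $h$.

The vectors $c$ and $c'$ have the same zero entries and the same ordering. So $\ip{b_F}{h'}>0$, and one index $l\in S$ maximizes both vectors over $S$. As $y^F$ and the types are invariant under positive scaling, we may assume $c_l=c_l'=1$.

For $j\in S$, the numbers $c_j$ and $c_j'$ are either both at most $e^{-J\epsilon}$, or within a factor $e^\epsilon$ of each other. Using the choice of $J$ and $\sum_{j\in S}\beta_jc_j'\ge\tau$, we get
\[
\sum_{j\in S}\beta_jc_j\le e^\epsilon\sum_{j\in S}\beta_jc_j'+2n\Gamma e^{-J\epsilon}
\le(e^\epsilon+\epsilon)\sum_{j\in S}\beta_jc_j'\le e^{2\epsilon}\sum_{j\in S}\beta_jc_j' .
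\]
The same holds with $c$ and $c'$ exchanged. Each coordinate of $y^F$ is a ratio of two such sums, so $\rho(y^F(h),y^F(h'))\le4\epsilon=\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:thr}}\label{app:thr}

\paragraph{The threshold.} Normalize $\ip{b_F}q=1$, and write $q$ as in Eq.~\eqref{eq:bary}. Put $s_j=c_j+\dots+c_n$ and $s_{n+1}=0$. Let $l_0$ be the first index with $F_{l_0}\not\subseteq F$. By Eq.~\eqref{eq:range}, $s_{l_0}\ge1/\Gamma$. Let $l\ge l_0$ be the first index with $s_{l+1}\le s_l/\Lambda$, and put $\theta=s_l$. Then $\theta\ge\Lambda^{-n}/\Gamma$ and $c_l\ge\theta/2$.

Let $G$ be the smallest face containing $F$ and $F_l$. Then $G\supsetneq F$ and $I(G)=I(F)\cap I(F_l)$. Put $I'=I(F)\setminus I(G)$. By Eq.~\eqref{eq:range} and the choice of $\tau$,
\begin{equation}\label{eq:gapq}
\ip{a_i}q\ge\frac\theta2\quad(i\in I'),\qquad \ip{b_G}q\le\frac{\Gamma\theta}\Lambda,\qquad n\tau\le\frac{\Gamma\theta}\Lambda<\frac\theta2 .
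\end{equation}
Likewise $\ip{a_i}q\le\Gamma\theta/\Lambda$ for $i\in I(G)$. So $I'$ is exactly the part of $I(F)$ kept by hard thresholding the slacks of $q$ at level $\theta/2$.

\paragraph{The system.} For $i\in I'$ let $\hat a_i=a_i/\ip{a_i}q$. The restrictions of these functionals to $\lin G$ have common kernel $\lin F$, so they span a space of dimension $k$. Choose $B\subseteq I'$, $|B|=k$, whose restrictions have the largest absolute determinant in this space. By Cramer's rule, for $i\in I'$,
\[
\hat a_i=\sum_{j\in B}\lambda_{ij}\hat a_j+e_i,\qquad|\lambda_{ij}|\le1,
\]
where $e_i$ vanishes on $\lin G$. For every face $H$ we have $|\ip{e_i}{g_H}|\le2(k+1)\Gamma/\theta\le4n\Gamma/\theta$, and this inner product is zero if $H\subseteq G$. By Eqs.~\eqref{eq:range} and~\eqref{eq:bary},
\begin{equation}\label{eq:res}
|\ip{e_i}h|\le\frac{4n\Gamma}\theta\ip{b_G}h\qquad\text{for all }h\in C .
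\end{equation}
The system consists of the $2k+1$ inequalities
\[
|\ip{\hat a_j-b_F}h|\le\frac{\ip{b_F}h}{4n}\quad(j\in B),\qquad \ip{b_G}h\le\frac{4\Gamma\theta}\Lambda\ip{b_F}h .
\]
To verify (i) and (ii), normalize $\ip{b_F}h=1$.

\paragraph{Property (i).} For $j\in B$, the assumption and Eq.~\eqref{eq:gapq} give
\[
|\ip{a_j}{h-q}|\le\frac{\ip{a_j}q+\tau}{8n}\le\frac{\ip{a_j}q}{4n}.
\]
The functional $b_G$ is a sum of at most $n$ normals indexed by $I(F)$. Hence $\ip{b_G}h\le2(\ip{b_G}q+n\tau)\le4\Gamma\theta/\Lambda$.

\paragraph{Property (ii).} For $i\in I'$, the system and Eqs.~\eqref{eq:gapq} and~\eqref{eq:res} give
\[
|\ip{\hat a_i}h-1|\le\sum_{j\in B}|\ip{\hat a_j}h-1|+|\ip{e_i}h|+|\ip{e_i}q|
\le\frac14+\frac{20n\Gamma^2}\Lambda=\frac12 .
\]
Hence $\ip{a_i}h>0$. \qed

\subsection{Proof of Lemma~\ref{lem:net}}\label{app:net}

By John's theorem, $Q=x_0+UQ_0$ for a matrix $U$ and a polytope with $\B\subseteq Q_0\subseteq d\B$. Since $Q$ lies in the cube, $\|U\|\le\sqrt d$. Write $Q_0=\{x:\ip{u_j}x\le1,\ j\le m\}$, where $|u_j|\le1$.

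Round all entries of $U$ and of the $u_j$ to the nearest multiples of $d^{-6}$, obtaining $U'$ and $Q_0'$. The gauge $\max_j\ip{u_j}x$ of $Q_0$ is at least $|x|/d$, and rounding changes it by at most $d^{-5.5}|x|$. So the gauge of $Q_0'$ lies within a factor $1\pm d^{-4.5}$ of that of $Q_0$. The Hausdorff distance between these two bodies is thus at most $2d^{-3.5}$.

As $\|U-U'\|\le d^{-5}$, the distance between $UQ_0$ and $U'Q_0'$ is at most $2d^{-3}+2d^{-4}\le3d^{-3}$. Hence $Q'=U'Q_0'+3d^{-3}\B$ satisfies both inclusions. It is determined by $md+d^2\le2md$ rounded entries, each with at most $d^7$ possible values. \qed

\begin{thebibliography}{99}
\bibitem{AM} A. Abdelkader and D. M. Mount. Economical Delone sets for approximating convex bodies. \emph{Proc. SWAT}, 2018.
\bibitem{AFM} S. Arya, G. D. da Fonseca and D. M. Mount. Optimal approximate polytope membership. \emph{Proc. SODA}, 2017.
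\bibitem{AK} B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. System Sci.} 74, 2008.
\bibitem{BP} I. B\'ar\'any and A. P\'or. On 0-1 polytopes with many facets. \emph{Adv. Math.} 161, 2001.
\bibitem{BLY} A. Bj\"orner, L. Lov\'asz and A. C. Yao. Linear decision trees: volume estimates and topological bounds. \emph{Proc. STOC}, 1992.
\bibitem{Da} S. Dasgupta. Coarse sample complexity bounds for active learning. \emph{Proc. NIPS}, 2005.
\bibitem{ES} E. Ezra and M. Sharir. A nearly quadratic bound for point-location in hyperplane arrangements, in the linear decision tree model. \emph{Discrete Comput. Geom.} 61, 2019.
\bibitem{Fr} M. L. Fredman. How good is the information theory bound in sorting? \emph{Theoret. Comput. Sci.} 1, 1976.
\bibitem{Gl} E. D. Gluskin. Diameter of the Minkowski compactum is approximately equal to $n$. \emph{Funct. Anal. Appl.} 15, 1981.
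\bibitem{GLN} J. Goes, G. Lerman and B. Nadler. Robust sparse covariance estimation by thresholding Tyler's M-estimator. arXiv:1706.08020, 2017.
\bibitem{GYY} R. L. Graham, A. C. Yao and F. F. Yao. Information bounds are weak in the shortest distance problem. \emph{J. ACM} 27, 1980.
\bibitem{Gu} T. Guyard, C. Oliveira, M. Schiffer, E. Uchoa and T. Vidal. Linear decision tree policies for integer linear programs. arXiv:2605.02582, 2026.
\bibitem{HR} T. P. Hettmansperger and R. H. Randles. A practical affine equivariant multivariate median. \emph{Biometrika} 89, 2002.
\bibitem{HKLM} M. Hopkins, D. M. Kane, S. Lovett and G. Mahajan. Point location and active learning: learning halfspaces almost optimally. \emph{Proc. FOCS}, 2020. arXiv:2004.11380.
\bibitem{KLM2} D. M. Kane, S. Lovett and S. Moran. Generalized comparison trees for point-location problems. \emph{Proc. ICALP}, 2018.
\bibitem{KLM} D. M. Kane, S. Lovett and S. Moran. Near-optimal linear decision trees for $k$-SUM and related problems. \emph{J. ACM} 66, 2019. arXiv:1705.01720.
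\bibitem{Me} S. Meiser. Point location in arrangements of hyperplanes. \emph{Inform. and Comput.} 106, 1993.
\bibitem{MadH} F. Meyer auf der Heide. A polynomial linear search algorithm for the $n$-dimensional knapsack problem. \emph{J. ACM} 31, 1984.
\bibitem{MTTV} G. L. Miller, S.-H. Teng, W. Thurston and S. A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \emph{J. ACM} 44, 1997.
\bibitem{Sc} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed. Cambridge University Press, 2014.
\bibitem{Ty} D. E. Tyler. A distribution-free M-estimator of multivariate scatter. \emph{Ann. Statist.} 15, 1987.
\bibitem{VW} C. Vernicos and C. Walsh. Flag-approximability of convex bodies and volume growth of Hilbert geometries. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.
\bibitem{YR} A. C. Yao and R. L. Rivest. On the polyhedral decision problem. \emph{SIAM J. Comput.} 9, 1980.
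\end{thebibliography}

\end{document}
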